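\documentclass[a4paper]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Alb}{Alb}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\ord}{ord}
\newcommand{\et}{\text{\'et}}
\newcommand{\pidiff}{\pi_1^{\mathrm{diff}}}
\newcommand{\cls}{\Omega^1_{\mathrm{cls}}}
\newcommand{\lgf}{\Omega^1_{\log}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
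\newcommand{\Fp}{\overline{\mathbb{F}}_p}

\begin{document}

\title[The Malcev--Grothendieck Theorem for Irregular Connections]{The
Malcev--Grothendieck Theorem for Irregular Connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a morphism of smooth complex varieties induces an equivalence on
all vector bundles with integrable connection, with no condition at infinity,
if and only if it induces an isomorphism of \'etale fundamental groups and a
bijection on the closed $1$-forms of every finite \'etale cover. In particular,
a simply connected smooth variety without nonconstant regular functions carries
no nontrivial connection. The proof rests on a global decomposition theorem for
irregular connections, which we obtain from the $p$-curvature and the Hodge
index theorem.
\end{abstract}

\maketitle

\section{Introduction}
Let $f:Y\rightarrow X$ be a morphism of smooth connected complex varieties which
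induces an isomorphism of \'etale fundamental groups. By a \emph{connection} we
mean an algebraic vector bundle with integrable connection, i.e.~a stratified
bundle. If $X$ and $Y$ are proper, then $f^*$ is an equivalence between the
categories of connections on $X$ and on $Y$. Indeed, connections are then the
same as representations of the topological fundamental group. This group is
finitely generated, and its profinite completion is the \'etale fundamental
group. By a theorem of Grothendieck \cite{Gro}, which builds on work of Malcev
\cite{Mal}, a homomorphism of finitely generated groups which is bijective on
profinite completions induces an equivalence on representations.

Without properness, this argument only reaches the regular singular
connections, and the conclusion fails for the others: the connection
$(\cO,d+dx)$ on $\A^1$ does not come from a point. In \cite[Thm.~5.4]{Kin},
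Kindler shows by an argument of Esnault that on a simply connected variety the
group $\Pic^\nabla$ of connections of rank one is the group of closed $1$-forms.
He relates this to the existence of nonconstant regular functions, which a
simply connected variety cannot have in positive characteristic
\cite[Prop.~4.3, Rem.~5.5]{Kin}.

Our main result says that closed $1$-forms are the only obstruction, in every
rank and for every morphism. A \emph{cover} will mean a connected finite
\'etale cover. For a cover $X'\rightarrow X$ we put $Y':=Y\times_XX'$, and we
write $\cls(X)$ for the space of closed algebraic $1$-forms on $X$.

\begin{theorem}\label{thm:main}
Let $f:Y\rightarrow X$ be a morphism of smooth connected complex varieties. The
following are equivalent.
\begin{enumerate}
\item\label{m1} The functor $f^*$ is an equivalence from the category of all
connections on $X$ to the category of all connections on $Y$.
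\item\label{m2} The map $\pi_1^{\et}(Y)\rightarrow\pi_1^{\et}(X)$ is bijective,
and so is $\Pic^\nabla(X')\rightarrow\Pic^\nabla(Y')$ for every cover $X'$ of
$X$.
\item\label{m3} The map $\pi_1^{\et}(Y)\rightarrow\pi_1^{\et}(X)$ is bijective,
and so is $\cls(X')\rightarrow\cls(Y')$ for every cover $X'$ of $X$.
\end{enumerate}
\end{theorem}

The morphism $f$ need not be proper or dominant, and the connections need not
be semisimple. Taking a point for the target, we obtain the complex analog of
Gieseker's conjecture for nonproper varieties.

\begin{corollary}\label{cor:gieseker}
Every connection on a smooth connected complex variety $U$ is trivial if and
only if $\pi_1^{\et}(U)=1$ and $H^0(U,\cO_U)=\C$.
\end{corollary}

There is a similar criterion for $f^*$ to preserve all differential Galois
groups. Let $\pidiff(X)$ be the Tannaka group of the category of connections on
$X$.

\begin{theorem}\label{thm:surj}
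Let $f:Y\rightarrow X$ be a morphism of smooth connected complex varieties.
Then $\pidiff(Y)\rightarrow\pidiff(X)$ is surjective if and only if
\begin{enumerate}
\item[(a)] $\pi_1^{\et}(Y)\rightarrow\pi_1^{\et}(X)$ is surjective, and
\item[(b)] for every cover $X'$ of $X$, a closed $1$-form on $X'$ has
logarithmic poles at infinity whenever its pullback to $Y'$ does.
\end{enumerate}
\end{theorem}

An irregular connection is not determined by its monodromy, and the additional
Stokes data live on a boundary which $f$ need not respect. We deal with this by
showing that, apart from twists of rank one, all irregularity comes from
regular functions. Let us call a connection on $X$ \emph{vertical} if it is
pulled back from the field of fractions of $H^0(X,\cO_X)$, in the sense of
Definition \ref{def:vertical}.

\begin{theorem}\label{thm:structure}
Let $E$ be a connection on a smooth connected complex variety $X$. On some
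cover $X'$ of $X$, the connection $E$ is a direct sum of quotients of
connections $L\otimes R\otimes N$, where $L$ has rank one, $R$ is regular
singular, and $N$ is vertical on $X'$. If $H^0(X,\cO_X)=\C$, then on $X'$ it is
a direct sum of connections $L\otimes R$.
\end{theorem}

The last assertion is a global form of the Turrittin--Levelt decomposition. The
closest earlier result known to us is due to Loray, Pereira and Touzet
\cite[Thm.~E]{LPT}. They prove that an irregular meromorphic
$\mathfrak{sl}_2$-connection on a projective manifold is, up to projective
birational equivalence, either pulled back from a curve or given by a closed
$1$-form after a generically finite base change. In positive characteristic,
Gieseker's conjecture for projective varieties is a theorem of Esnault and
Mehta \cite{EM}, and the analog of Grothendieck's theorem for surjective
morphisms of smooth projective varieties is proven in \cite{SZ}, see also
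\cite{Lan}. We prove nothing about stratified bundles in positive
characteristic, which serves here only as a tool.

In Section \ref{sec:spectral} we assemble the eigenvalues of the $p$-curvatures
of a connection into closed $1$-forms on a ramified covering. Controlling
irregular singularities by these eigenvalues, uniformly in $p$, is an idea of
Mochizuki \cite{Moc}, which builds on \cite{Kat70} and \cite{LP}. In Section
\ref{sec:polar} we study the polar parts of such forms. The use of the Albanese
variety there follows Neeman \cite{Nee} and Totaro \cite{Tot}, and is in the
spirit of Zuo's factorization theorem for representations \cite{Zuo}. In
Section \ref{sec:structure} we show that certain spectral projectors of the
$p$-curvature have poles bounded independently of $p$. They therefore exist in
characteristic $0$, and this gives Theorem \ref{thm:structure}. Section
\ref{sec:main} contains the proofs of Theorems \ref{thm:main} and
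\ref{thm:surj}, and Section \ref{sec:examples} the corollary and some examples.

\section{Spectral Forms}\label{sec:spectral}
Varieties are integral, separated and of finite type over $\C$. We suppress base
points, write $\cO(X)$ for $H^0(X,\cO_X)$, and say \emph{regular} for a
connection with regular singularities. The Tannakian category generated by a
connection $E$ is denoted by $\langle E\rangle$, and its group by $G(E)$. We
write $\lgf(X)$ for the space of $1$-forms with logarithmic poles on a normal
crossings compactification of $X$. The following facts are well known.

\begin{theorem}\label{thm:known}
Let $E$ be a connection on a smooth variety $X$, and let $g:W\rightarrow X$ be a
dominant morphism of smooth varieties.
\begin{enumerate}
\item\label{k:open} Restriction to a dense open subset of $X$ does not change
$G(E)$. If the complement has codimension $\geq2$, it is an equivalence of
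categories.
\item\label{k:cover} The maximal profinite quotient of $\pidiff(X)$ is
$\pi_1^{\et}(X)$, and for a cover $X'$ the group $\pidiff(X')$ is the preimage
of $\pi_1^{\et}(X')$, see \cite[\S1.4]{Kat87}. Hence $G(E)$ becomes connected
on a cover, and $G(g^*E)$ has finite index in $G(E)$.
\item\label{k:rh} Regular connections are stable under pullbacks, tensor
products and subquotients, and monodromy identifies them with the
representations of $\pi_1(X(\C))$. If $g^*E$ is regular, so is $E$. See
\cite[II.4, II.5]{Del70}.
\item\label{k:ext} Let $X$ be the complement of a strict normal crossings
divisor $D$ in a smooth variety. If $E$ is regular at the generic points of
$D$, it extends across $D$ with logarithmic poles. If moreover the local
monodromies are trivial, it extends without poles. See \cite[II.5]{Del70} and
\cite[Ch.~I, \S4]{AB}.
\item\label{k:hodge} Global logarithmic forms on a normal crossings
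compactification of $X$ are closed and inject into $H^*(X,\C)$, and
$\lgf(X)=F^1H^1(X,\C)$, see \cite[\S3.2]{Del71}.
\item\label{k:gro} Finitely generated linear groups are residually finite
\cite{Mal}. Let $\Gamma'\rightarrow\Gamma$ be a homomorphism of finitely
generated groups. If it is surjective on profinite completions, then $\Gamma'$
and $\Gamma$ have the same Zariski closure in every finite dimensional complex
representation of $\Gamma$. If it is bijective on profinite completions, it
induces an equivalence on such representations \cite[Thm.~1.2]{Gro}.
\end{enumerate}
\end{theorem}

For the assertion on Zariski closures, define the representation and a
polynomial vanishing on the image of $\Gamma'$ over a finitely generated ring,
and reduce modulo its maximal ideals.

Next we fix a way of reducing modulo $p$. Choose a nonprincipal ultrafilter on
the set of primes. The words \emph{almost all $p$} refer to this ultrafilter,
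and so do limits and boundedness of sequences indexed by $p$. The ultraproduct
of the fields $\Fp$ is algebraically closed, of characteristic $0$, and has the
cardinality of $\C$. We identify it with $\C$.

Any finite collection of varieties, morphisms, coherent sheaves, connections
and rational sections is defined over a finitely generated ring
$\Lambda\subset\C$. The inclusion of $\Lambda$ comes from homomorphisms
$\Lambda\rightarrow\Fp$, well defined for almost all $p$, and we denote the
resulting reductions by an index $p$. Whatever holds over a dense open subset of
$\Spec\Lambda$ holds for almost all $p$. Thus smoothness, irreducibility,
orders of vanishing and intersection numbers are preserved. By generic base
change, for a coherent sheaf $\mathcal{F}$ on a projective variety $S$,
\begin{equation}\label{eq:ultra}
H^0(S,\mathcal{F})\ \text{ is the ultraproduct of the spaces }\
H^0(S_p,\mathcal{F}_p).
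\end{equation}

Let $K$ be the function field of a variety of dimension $n$, and $M$ a
connection of rank $r$ over $K$. The $p$-curvature
$\psi_p\in\End(M_p)\otimes F^*\Omega^1_{K_p}$, where $F$ is the absolute
Frobenius, is given by
\[\psi_p(\xi)=\nabla(\xi)^p-\nabla(\xi^p).\]
The $\psi_p(\xi)$ commute with each other and with the connection
\cite[\S5]{Kat70}.

\begin{definition}
Forms $\lambda_1,\ldots,\lambda_r\in\Omega^1_K$ are the \emph{spectral forms} of
$M$ if for almost all $p$
\[\det(\tau-\psi_p)=\prod_{j=1}^r(\tau-F^*\lambda_{j,p})
\quad\text{in }\mathrm{Sym}(F^*\Omega^1_{K_p})[\tau].\]
\end{definition}

In this case the eigenvalues of $\psi_p(\xi)$ are the $\lambda_{j,p}(\xi)^p$.
Spectral forms are unique up to order. They are compatible with finitely
generated extensions of $K$, because the $p$-curvature is.

\begin{proposition}\label{prop:exist}
After a finite extension of $K$, the connection $M$ has spectral forms.
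\end{proposition}
\begin{proof}
Let $z_1,\ldots,z_n$ be a transcendence basis of $K$ with dual derivations
$\partial_i$, and write $\nabla(\partial_i)=\partial_i+A_i$ in a basis of $M$.
On a smooth projective model $S$ of $K$, choose an effective divisor $\Theta$
which bounds the poles of the $\partial_i$ and of the $A_i$. Then $\partial_i$
maps $\cO(m\Theta)$ to $\cO((m+2)\Theta)$. Modulo $p$ we have $\partial_i^p=0$,
so $\psi_p(\partial_i)=\nabla(\partial_i)^p$ has entries in
$H^0(S_p,\cO(2p\Theta_p))$.

Since $\partial_k(\psi_p(\partial_i))=[\psi_p(\partial_i),A_k]$, the
coefficients of the polynomial
\[\det\Big(\tau-\sum_it_i\psi_p(\partial_i)\Big)\in K_p[\tau,t_1,\ldots,t_n]\]
are killed by all $\partial_k$. So they are $p$-th powers, as observed in
\cite{LP}, and their $p$-th roots lie in $H^0(S_p,\cO(2r\Theta_p))$. By
\eqref{eq:ultra}, the polynomials having these roots as coefficients are the
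reductions $Q_p$ of one polynomial $Q\in K[\tau,t_1,\ldots,t_n]$.

The $\psi_p(\partial_i)$ commute, so over an algebraic closure $Q_p$ is a
product of $r$ factors of the shape $\tau-\sum_i\ell_it_i$. This condition is
given by polynomial equations over $\Z$ in the coefficients, because the map
from the factors to their product is a finite morphism of affine spaces over
$\Z$. Hence $Q=\prod_j(\tau-\sum_i\ell_{ij}t_i)$ over a finite extension of $K$,
and we take $\lambda_j=\sum_i\ell_{ij}dz_i$.
\end{proof}

Assume now that $M$ has spectral forms, and let $J\subset\{1,\ldots,r\}$ be such
that $\lambda_j\neq\lambda_k$ whenever $j\in J$ and $k\notin J$. We denote by
$e_{J,p}\in\End(M_p)$ the projector onto the generalized eigenspaces of $\psi_p$
which belong to $J$, along the remaining ones. If $\xi$ is a derivation with
$(\lambda_j-\lambda_k)(\xi)\neq0$ for all such $j,k$, then $e_{J,p}$ is a
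polynomial in $\psi_p(\xi)$ with coefficients in the field $K_p^p$. In
particular it is \emph{horizontal}.

\begin{lemma}\label{lem:interior}
Suppose that $M$ comes from a connection $E$ on a smooth variety $U$ with
function field $K$. Then the $\lambda_j$ have no poles on $U$. If $\xi$ is a
vector field on $U$ such that $(\lambda_j-\lambda_k)(\xi)$ is invertible for all
$j\in J$, $k\notin J$, then $e_{J,p}$ is an endomorphism of $E_p$ on $U_p$.
\end{lemma}
\begin{proof}
For a local vector field $\xi$, the map $\psi_p(\xi)$ is an endomorphism of
$E_p$, so its eigenvalues are integral. This gives the first claim. In the
second, the factors of the characteristic polynomial of $\psi_p(\xi)$ belonging
to $J$ and to its complement have invertible resultant. Hence $e_{J,p}$ is a
polynomial in $\psi_p(\xi)$ with regular coefficients.
\end{proof}

We need a similar statement at the singularities. Let $v$ be a divisorial
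valuation of $K$, with ring $\cO_v$. Choose a uniformizer $z_1$, and units
$z_2,\ldots,z_n$ lifting a transcendence basis of the residue field. The
$dz_i/z_i$ form a basis of the $\cO_v$-module generated by all $dz/z$ with
$z\in K^\times$. We measure the \emph{order} of a form with respect to this
lattice, and call forms of order $\geq0$ \emph{logarithmic at $v$}. The lattice
is compatible with finite extensions of $K$. A form $da$ is logarithmic if and
only if $a\in\cO_v$.

After a finite extension of $(K,v)$, there is a basis of $M$ in which
\begin{equation}\label{eq:hlt}
\nabla=d+\diag(da_1,\ldots,da_r)+A,
\end{equation}
where $a_i\in K$ and the entries of $A$ are logarithmic at $v$. Over the
completion this is the Hukuhara--Levelt--Turrittin theorem, see
\cite[\S\S2.2--2.3]{Ked}. One descends to $K$ by approximating the $a_i$ and the
basis, since a base change sufficiently close to the identity preserves the
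shape \eqref{eq:hlt}. By the same theorem, $M$ is regular at $v$ if and only if
all $a_i$ lie in $\cO_v$, and $\End(M)$ is regular at $v$ if and only if all
$a_i-a_k$ do. Part (1) of the next proposition is a version of the comparison
between irregular values and $p$-curvature in \cite[\S2]{Moc}.

\begin{proposition}\label{prop:local}
Let $M$, $\lambda_j$ and $v$ be as above.
\begin{enumerate}
\item After renumbering, $\lambda_j-da_j$ is logarithmic at $v$ for all $j$.
Hence $M$ (resp.~$\End(M)$) is regular at $v$ if and only if all $\lambda_j$
(resp.~all $\lambda_j-\lambda_k$) are logarithmic at $v$.
\item Suppose that $\lambda_j-\lambda_k$ has order $\leq0$ for all $j\in J$,
$k\notin J$. Then, in any fixed basis of $M$, the pole order of $e_{J,p}$ at
$v_p$ is bounded independently of $p$.
\end{enumerate}
\end{proposition}
\begin{proof}
We may extend $K$ and use the basis \eqref{eq:hlt}. For $m\in\Z^n$ let
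$\xi=\sum_im_iz_i\partial/\partial z_i$. Reduce modulo $p$, and let
$(\widehat{\cO},\mathfrak{m})$ be the completed valuation ring of $v_p$. Then
$\xi^p=\xi$, and $\xi$ preserves all powers of $\mathfrak{m}$.

Group the indices $i$ into blocks according to the class of $\xi(a_i)$ modulo
$\widehat{\cO}$. Then $\nabla(\xi)=\xi+\ell+A_0$, where $A_0$ is an integral
matrix and $\ell$ is a diagonal matrix which on each block is a scalar
$\xi(a_i)$, with $i$ in that block. Write $A^{\mathrm{d}}$ and $A^{\mathrm{o}}$
for the block diagonal and the off-diagonal part of a matrix $A$. For an
integral off-diagonal matrix $C$ consider the equation
\[[\ell,C]=C\,(A_0+A_0C)^{\mathrm{d}}-(A_0+A_0C)^{\mathrm{o}}-\xi(C).\]
The inverse of $[\ell,\cdot\,]$ multiplies each off-diagonal entry by an element
of $\mathfrak{m}$. By the contraction principle there is a solution, and it has
entries in $\mathfrak{m}$. The equation says that
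\[(1+C)^{-1}\circ\nabla(\xi)\circ(1+C)=\xi+\ell+(A_0+A_0C)^{\mathrm{d}}.\]
So the lattice $\widehat{\cO}^r$ is a direct sum of lattices, one for each block,
on which $\nabla(\xi)=\xi(a_i)+\nabla'$, with $\nabla'$ preserving the lattice.
Jacobson's formula reads $(\nabla'+b)^p=\nabla'^p+b^p+\xi^{p-1}(b)$ for a scalar
$b$. As $\xi^p=\xi$, on such a summand we get
\begin{equation}\label{eq:block}
\psi_p(\xi)=\xi(a_i)^p+(\nabla'^p-\nabla'),
\end{equation}
and the second term is an endomorphism of the lattice.

Comparing eigenvalues for almost all $p$, we find a permutation $\sigma$ such
that $\lambda_j(\xi)-\xi(a_{\sigma(j)})\in\cO_v$ for all $j$. For fixed $\sigma$
this is a linear condition on $m$. Since $\Z^n$ is not contained in a finite
union of proper linear subspaces, one $\sigma$ works for all $m$. This proves
(1).

For (2), we can choose $m$ such that $v((\lambda_j-\lambda_k)(\xi))\leq0$ for
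all $j\in J$, $k\notin J$, again by avoiding finitely many proper subspaces. On
each summand the eigenvalues of $\nabla'^p-\nabla'$ are integral. If one of them
belongs to $J$ and another does not, their difference is therefore a unit. As in
Lemma \ref{lem:interior}, it follows from \eqref{eq:block} that $e_{J,p}$
preserves each summand. So $e_{J,p}$ is integral in the basis \eqref{eq:hlt},
and a fixed base change introduces only bounded poles.
\end{proof}

\begin{corollary}\label{cor:closed}
Let $D$ be a strict normal crossings divisor on a smooth projective variety $S$,
and $E$ a connection on $S\setminus D$ which has spectral forms over $\C(S)$.
Then they lie in $\cls(S\setminus D)$.
\end{corollary}
\begin{proof}
By Lemma \ref{lem:interior} and Proposition \ref{prop:local}(1), $d\lambda_j$ is
a global section of $\Omega^2_S(\log D)$. It is exact on $S\setminus D$, hence
zero by Theorem \ref{thm:known}(\ref{k:hodge}).
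\end{proof}

The closedness also follows from Bitoun's theorem that $p$-supports are
Lagrangian \cite{Bit}.

\section{Divisors of Polar Parts}\label{sec:polar}
On a projective variety with a fixed ample class $H$, we write $\deg$ for the
intersection number with the complementary power of $H$. Let $P$ be a nef class
and $0\leq j\leq d-2$, where $d$ is the dimension. By the Hodge index theorem,
the form $q(x,y)=\deg(x\cdot y\cdot P^j)$ on real Cartier divisor classes has at
most one positive eigenvalue. (Pass to a resolution, approximate the nef
classes by ample ones, and restrict to a complete intersection surface.) Modulo
the radical, a subspace on which $q\geq0$ thus has dimension at most one. We use
this in the following form:
\begin{equation}\label{eq:hodge}
\begin{gathered}
\text{if }q(x,x)\geq0,\quad q(y,y)\geq0,\quad q(x,y)=0,\quad q(x,H)>0,\\
\text{then }q(y,\cdot\,)=t\,q(x,\cdot\,)\text{ for some }t\in\R.
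\end{gathered}
\end{equation}

\begin{lemma}\label{lem:disjoint}
On a projective variety of dimension $d$, let $P$ be a nef class, $Q$ a nonzero
effective nef Cartier divisor, and $B$ a nonnegative real combination of
effective Cartier divisors disjoint from $Q$. If $0\leq j\leq d-1$ and
$\deg(B\cdot P^j)>0$, then $\deg(Q\cdot P^j)>0$.
\end{lemma}
\begin{proof}
This is clear for $j=0$. Let $j\geq1$, and put
$q(x,y)=\deg(x\cdot y\cdot P^{j-1})$. Since $mH-P$ is nef for large $m$, we have
$\deg(B\cdot P^{j-1})>0$, so $q(Q,H)>0$ by induction. If $q(Q,P)$ were zero, then
\eqref{eq:hodge} would make $q(P,B)$ a multiple of $q(Q,B)=0$, contrary to the
assumption.
\end{proof}

For the rest of this section, $S$ is a smooth projective variety of dimension
$n$, and $D\subset S$ is a strict normal crossings divisor. We say that a class
in $H^1(S,\cO_S)$ \emph{vanishes on} a subvariety $W$ if its pullback to a
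resolution $\widetilde{W}$ is zero.

\begin{lemma}\label{lem:albanese}
Let $W_1,\ldots,W_m$ be closed subvarieties of $S$. There is a morphism
$\alpha:S\rightarrow A$ to an abelian variety which maps each $W_i$ to a point,
such that $\alpha^*H^1(A,\cO_A)$ is the space of classes vanishing on all $W_i$.
\end{lemma}
\begin{proof}
Let $A$ be the cokernel of $\prod_i\Alb(\widetilde{W}_i)\rightarrow\Alb(S)$.
Albanese maps induce isomorphisms on $H^1(\cdot,\cO)$, and this functor is exact
on abelian varieties up to isogeny.
\end{proof}

\begin{definition}
A \emph{polar part} is a global section of $\cO_S(*D)/\cO_S$. A finite
dimensional space $V$ of polar parts is \emph{resolved} if the subsheaf of
$\cO_S(*D)$ generated by $1$ and the local representatives of the elements of
$V$ is invertible. We then write this sheaf as $\cO_S(P_V)$, and we abbreviate
$P_{\C c}$ to $P_c$.
\end{definition}

By Hironaka's theorem, finitely many given spaces become resolved after blowing
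up over $D$. The divisor $P_V$ is effective and supported on $D$, it is nonzero
if $V\neq0$, and $P_c\leq P_V$ for $c\in V$. As $V$ generates the sheaf
$\cO_S(P_V)|_{P_V}$, the divisor $P_V$ is \emph{nef}, and so is its reduction
modulo almost all $p$. (Compare the nefness of irregularity divisors in
\cite{Ked3}.) The boundary map sends a polar part $c$ to a class
$[c]\in H^1(S,\cO_S)$, which is zero on $S\setminus P_c$.

A form $\lambda\in\cls(S\setminus D)$ is locally, in the analytic topology, the
sum of a logarithmic form and of $da$, for a meromorphic function $a$ which is
unique up to holomorphic functions. By GAGA, these functions define a polar
part, the \emph{polar part of $\lambda$}. It is zero if and only if $\lambda$ is
logarithmic.

\begin{proposition}\label{prop:dichotomy}
Let $\cC$ be a nonempty finite set of nonzero polar parts, with span $V$. Assume
that $V$ and the lines $\C c$, $c\in\cC$, are resolved, and put $P=P_V$. Then at
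least one of the following holds.
\begin{enumerate}
\item[(i)] There are a surjective morphism $h:S\rightarrow T$ to a projective
variety and a big effective Cartier divisor $P_T$ on $T$ with $P=h^*P_T$.
\item[(ii)] There is a subspace $V_0\subsetneq V$ with the following property.
Let $B$ be an effective $\R$-divisor on $S$, each of whose components is
disjoint from $P_c$ for some $c\in\cC\setminus V_0$. If
$\deg(B^2\cdot P^j)\geq0$ for $0\leq j\leq n-2$, then $B=0$.
\end{enumerate}
\end{proposition}
\begin{proof}
Let $\nu\geq1$ be the numerical dimension of $P$, the largest integer with
$\deg(P^\nu)>0$. If $\nu=n$, then (i) holds with $T=S$. So let $\nu<n$. Since
$\cO_S(P)|_P$ is globally generated, $P^\nu$ is the class of an effective cycle.
Let $\Phi_1,\ldots,\Phi_m$ be its components, and define
\[V_0:=\{c\in V\mid[c]\text{ vanishes on all }\Phi_i\}.\]

Assume first that $V_0=V$. Pulling back the extension
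$0\rightarrow\cO_S\rightarrow\cO_S(P)\rightarrow\cO_S(P)|_P\rightarrow0$ along
the surjection $V\otimes\cO_S\rightarrow\cO_S(P)|_P$ gives an extension
\[0\longrightarrow\cO_S\longrightarrow\mathcal{V}_S\longrightarrow
V\otimes\cO_S\longrightarrow0\]
with class $c\mapsto[c]$, and a surjection $\mathcal{V}_S\rightarrow\cO_S(P)$.
Let $\alpha:S\rightarrow A$ be attached to the $\Phi_i$ by Lemma
\ref{lem:albanese}. Then $\mathcal{V}_S$ is the pullback of an extension
$\mathcal{V}$ of $V\otimes\cO_A$ by $\cO_A$. We obtain a morphism
$h:S\rightarrow\mathbb{P}(\mathcal{V})$ over $A$ with $h^*\cO(1)=\cO_S(P)$. Let
$T$ be its image. The section $\cO_A\rightarrow\mathcal{V}$ cuts out a Cartier
divisor $P_T$ on $T$ with $h^*P_T=P$. It is nef, of numerical dimension $\nu$.

The class $P$ is numerically trivial on each $\Phi_i$, because
$\deg(P^{\nu+1})=0$, and $\alpha$ contracts $\Phi_i$. So $h$ maps each $\Phi_i$
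to a point. Let $d=\dim T$, and let $H_T$ be ample on $T$. Then
$P_T^\nu\cdot H_T^{d-\nu}>0$, so $\deg(P^\nu\cdot h^*H_T^{d-\nu})>0$ by the
projection formula. This forces $d=\nu$. Hence $P_T$ is big, and (i) holds.

Assume now that $V_0\neq V$, and let $B\neq0$ satisfy the conditions in (ii). Let
$j\leq n-1$ be maximal with $\deg(B\cdot P^j)>0$. Choose a component $B_1$ of $B$
with $\deg(B_1\cdot P^j)>0$, and $c\in\cC\setminus V_0$ with
$B_1\cap P_c=\emptyset$. We will reach a contradiction by showing that
$c\in V_0$.

By Lemma \ref{lem:disjoint}, $\deg(P^{j+1})\geq\deg(P_c\cdot P^j)>0$. Thus
$j+1\leq\nu<n$, and we can consider $q(x,y)=\deg(x\cdot y\cdot P^j)$. We have
$q(P,H)>0$ and $q(B,B)\geq0$. By the choice of $j$, we have $q(P,W)=0$ for every
component $W$ of $B$. So \eqref{eq:hodge} gives
\[q(B,\cdot\,)=t\,q(P,\cdot\,),\]
where $t>0$ because $q(B,H)>0$. It follows that $q(P,P)=0$, so $\nu=j+1$. From
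$0\leq q(P_c,P)\leq q(P,P)$ and \eqref{eq:hodge} we see that $q(P_c,\cdot\,)$ is a
multiple of $q(P,\cdot\,)$ as well. In particular
\begin{equation}\label{eq:pc}
q(P_c,W)=0\quad\text{for every component $W$ of $B$.}
\end{equation}

Write $B=B'+B''$, where $B'$ collects the components disjoint from $P_c$. We
claim that $q(B',W)=0$ for every component $W$ of $B''$. If $W\subset P_c$, then
$W$ does not meet $B'$. Otherwise $P_c|_W$ is a nonzero effective nef divisor on
$W$, disjoint from $B'|_W$. If $q(B',W)$ were positive, then Lemma
\ref{lem:disjoint} on $W$ would give $q(P_c,W)>0$, contradicting \eqref{eq:pc}.
This proves the claim, and therefore
\[q(B',B')=q(B',B)=t\,q(B',P)=0.\]
Applying \eqref{eq:hodge} once more, we get $q(B',\cdot\,)=t'q(P,\cdot\,)$. Here
$t'>0$, because $B_1$ is a component of $B'$.

Let $\alpha':S\rightarrow A'$ be attached to the components of $B'$ by Lemma
\ref{lem:albanese}, and let $\theta$ be the pullback of an ample class on $A'$.
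Then $q(B',\theta)=0$, hence $\deg(\theta\cdot P^\nu)=q(P,\theta)=0$. So $\alpha'$
maps each $\Phi_i$ to a point. On the other hand $[c]$ vanishes on the components
of $B'$, as they lie in $S\setminus P_c$, so $[c]$ comes from $A'$. Hence $[c]$
vanishes on all $\Phi_i$, which means that $c\in V_0$.
\end{proof}

\section{The Decomposition of a Connection}\label{sec:structure}
Let $X$ be a smooth variety, and $K_X\subset\C(X)$ the field of fractions of
$\cO(X)$. It is finitely generated over $\C$, although the ring $\cO(X)$ need not
be. It is algebraically closed in $\C(X)$: an element which is algebraic over
$K_X$ becomes integral over $\cO(X)$, and hence regular, after multiplication by
a nonzero regular function. Choose a finitely generated subalgebra of $\cO(X)$
with field of fractions $K_X$. It defines a dominant morphism
\[\rho:X\longrightarrow Z\]
to an affine variety, whose general fibers are smooth and connected.

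\begin{theorem}\label{thm:indecomposable}
Let $E$ be an indecomposable connection on $X$ such that $G(E)$ is connected.
Then $\End(E)$ is regular on the general fibers of $\rho$.
\end{theorem}
\begin{proof}
By Proposition \ref{prop:exist} and resolution of singularities, there are a
smooth projective variety $S$, a strict normal crossings divisor $D$, and a
proper, surjective, generically finite morphism $g:S\setminus D\rightarrow X$,
such that $g^*E$ has spectral forms $\lambda_1,\ldots,\lambda_r$ over $\C(S)$.
They are closed by Corollary \ref{cor:closed}. Let $c_j$ be the polar part of
$\lambda_j$, let $\cC$ be the set of nonzero differences $c_j-c_k$, and let $V$ be
its span. After blowing up, we may assume that $V$ and the lines $\C c$,
$c\in\cC$, are resolved. Put $P=P_V$. By Proposition \ref{prop:local}(1),
$\End(g^*E)$ is regular along the components of $D$ which are not in $P$. If
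$\cC$ is empty we are done, so we may apply Proposition \ref{prop:dichotomy}.

Suppose that we are in case (i). As $P_T$ is big, the field $\C(T)$ is generated
by functions with poles only on $P_T$. These are regular on $S\setminus D$, and
hence integral over $\cO(X)$, because $g$ is proper and generically finite. So
all elements of $\C(T)$ are algebraic over $K_X$, and $h$ is constant on every
component $W$ of a general fiber of $\rho\circ g$. Since $P=h^*P_T$, the closure
of $W$ in $S$ does not meet $P$. By Theorem \ref{thm:known}(\ref{k:ext}),
$\End(g^*E)$ has a logarithmic extension to $S\setminus P$, so it is regular on
$W$. One such $W$ dominates the corresponding fiber of $\rho$, and the assertion
follows.

It remains to exclude case (ii). In this case
\[J:=\{j\mid c_j-c_1\in V_0\}\]
is a nonempty proper subset of $\{1,\ldots,r\}$, and $c_j-c_k\in\cC\setminus V_0$
for $j\in J$, $k\notin J$. Fix a basis of $g^*E$ over $\C(S)$. Let $B_p$ be the
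smallest effective divisor on $S_p$ which bounds the poles of the entries of
$e_{J,p}$. Lemma \ref{lem:interior} applies on some dense open subset of $S$, so
all $B_p$ are supported on the reductions of finitely many prime divisors
$\Delta_1,\ldots,\Delta_m$ of $S$. We can thus regard $B_p$ as a divisor on $S$.
The linear subsystem of $|B_p|$ on $S_p$ spanned by $1$ and the entries of
$e_{J,p}$ has no fixed component. Since the reduction of $P$ is nef, this gives
\begin{equation}\label{eq:movable}
\deg(B_p^2\cdot P^j)\geq0\quad\text{for }0\leq j\leq\dim S-2.
\end{equation}

We claim that the coefficient of $\Delta=\Delta_i$ in $B_p$ is bounded if
$\Delta$ meets $P_c$ for every $c\in\cC\setminus V_0$. Let $j\in J$, $k\notin J$,
put $c=c_j-c_k$, and choose $x\in\Delta\cap P_c$. Near $x$ we have
$\lambda_j-\lambda_k=da+\eta$, where $\eta$ is logarithmic and $1/a$ is a local
equation of $P_c$. The section $da/a$ of $\Omega^1_S(\log D)$ does not vanish at
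$x$, since it has a nonzero residue there, whereas $\eta/a$ does vanish at $x$.
Hence
\[\lambda_j-\lambda_k=a\,(da/a+\eta/a),\]
viewed as a rational section of $\Omega^1_S(\log D)$, has order
$\ord_\Delta(a)\leq0$ along $\Delta$. If $\Delta\subset D$, the claim now follows
from Proposition \ref{prop:local}(2). If $\Delta\not\subset D$, it follows from
Lemma \ref{lem:interior}, applied to a general vector field near the generic
point of $\Delta$.

Let $m_p$ be the largest coefficient of $B_p$. If $m_p$ is unbounded, then
$B=\lim B_p/m_p$ is a nonzero effective $\R$-divisor. By the claim, each of its
components is disjoint from some $P_c$ with $c\in\cC\setminus V_0$. Together with
\eqref{eq:movable}, this contradicts (ii). So the divisors $B_p$ are bounded.

By \eqref{eq:ultra}, the $e_{J,p}$ are the reductions of one matrix $e$ over
$\C(S)$. It is horizontal and idempotent of trace $\#J$, because its reductions
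are. As $G(E)$ is connected, it is also the group of $g^*E$ on any dense open
subset, by Theorem \ref{thm:known}(\ref{k:open}) and (\ref{k:cover}). So $e$ comes
from a nontrivial idempotent endomorphism of the connection $E$, which is a
contradiction.
\end{proof}

\begin{lemma}\label{lem:rankone}
The map $\omega\mapsto(\cO_X,d+\omega)$ induces an isomorphism of
$\cls(X)/\lgf(X)$ onto the quotient of $\Pic^\nabla(X)$ by the subgroup of regular
connections.
\end{lemma}
\begin{proof}
The connection $d+\omega$ is regular if and only if $\omega$ is logarithmic. Let
$(L,\nabla)$ have rank one, and extend $L$ to a line bundle on a normal crossings
compactification $(\overline{X},D)$. The obstruction to a logarithmic connection
on this extension is the image of $c_1(L)=0$ in
$\mathrm{Gr}^1_FH^2(X,\C)=H^1(\overline{X},\Omega^1(\log D))$. So there is such a
connection $\nabla_0$, possibly not integrable. Put $\omega=\nabla-\nabla_0$. The
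curvature $-d\omega$ of $\nabla_0$ is logarithmic and exact, hence zero.
\end{proof}

\begin{definition}\label{def:vertical}
A connection $N$ on $X$ is \emph{vertical} if there are a smooth dense open
subset $Z^\circ\subset Z$ and a connection $N_0$ on $Z^\circ$, such that
$N\cong\rho^*N_0$ on $\rho^{-1}(Z^\circ)$.
\end{definition}

This does not depend on the choice of $Z$. For any connection $M$ on $X$, let
$M_0$ be the space of sections of $M$ on the generic fiber of $\rho$ which are
horizontal relative to $K_X$. This fiber is geometrically connected, so
$\cO\otimes_{K_X}M_0\rightarrow M$ is injective. By integrability, local lifts of
the derivations of $K_X$ act on $M_0$, independently of the lift. Thus $M_0$ is a
connection over $K_X$, and by Theorem \ref{thm:known}(\ref{k:open}) it generates a
vertical subconnection $M^{\mathrm{v}}\subset M$. In particular, a connection is
vertical if and only if it is trivial on the generic fiber. So all objects of
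$\langle N\rangle$ are vertical if $N$ is.

\begin{proof}[Proof of Theorem \ref{thm:structure}]
After passing to a cover, $G(E)$ is connected, and so are the groups of the direct
summands of $E$. So we may assume that $E$ is indecomposable, of rank $r$. By Lemma
\ref{lem:rankone}, $\det E$ is the product of a regular connection and of some
$(\cO_X,d+\omega)$. Put $L=(\cO_X,d+\omega/r)$ and $M=L^\vee\otimes E$. On a
general fiber $X_z$ of $\rho$, both $\det M$ and $\End(M)$ are regular, the latter
by Theorem \ref{thm:indecomposable}. Then $M$ is regular on $X_z$, since in
\eqref{eq:hlt} the sum and the differences of the $a_i$ are integral.

Let $R$ be the regular connection on $X$ with the same monodromy as $M$. Then
$R|_{X_z}\cong M|_{X_z}$. Put $N=(R^\vee\otimes M)^{\mathrm{v}}$. All our data are
defined over a countable algebraically closed field $k_0$, and we may choose $z$
generic over $k_0$. Then $X_z$ is obtained from the generic fiber over $k_0(Z)$ by
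an extension of the ground field, and such extensions commute with taking
horizontal sections. So $N|_{X_z}$ contains every horizontal morphism
$R|_{X_z}\rightarrow M|_{X_z}$. The evaluation map $R\otimes N\rightarrow M$ is
therefore surjective on $X_z$. Being horizontal, it is surjective on $X$.

Finally, the property $\cO(X)=\C$ passes to covers. If it holds, then $Z$ is a
point and $M$ itself is regular.
\end{proof}

\section{Pulling Back Connections}\label{sec:main}
Let $f:Y\rightarrow X$ be a morphism of smooth varieties. We say that a connection
$E$ on $X$ is \emph{preserved} if the inclusion $G(f^*E)\subset G(E)$ is an
equality, i.e.~if $f^*:\langle E\rangle\rightarrow\langle f^*E\rangle$ is an
equivalence. In this case all objects of $\langle E\rangle$ are preserved. The
following is a form of Goursat's lemma.

\begin{lemma}\label{lem:goursat}
Let $E_1$ and $E_2$ be preserved. Assume that objects $M_1\in\langle E_1\rangle$
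and $M_2\in\langle E_2\rangle$ are isomorphic whenever $f^*M_1\cong f^*M_2$. Then
$E_1\oplus E_2$ is preserved.
\end{lemma}
\begin{proof}
Let $G'\subset G\subset G(E_1)\times G(E_2)$ be the groups of $f^*(E_1\oplus E_2)$
and of $E_1\oplus E_2$. Both surject onto both factors. Let $G_1'\subset G_1$ be
their intersections with the first factor, which are normal in $G(E_1)$. Take for
$M_1$ a faithful representation of $G(E_1)/G_1'$. The action of $G'$ on it factors
through $G'/G_1'=G(E_2)$, so $f^*M_1\cong f^*M_2$ for some
$M_2\in\langle E_2\rangle$. Then $M_1\cong M_2$, so $G_1$ acts trivially on $M_1$.
Hence $G_1=G_1'$ and $G=G'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:surj}]
Assume that $\pidiff(Y)\rightarrow\pidiff(X)$ is surjective. By Theorem
\ref{thm:known}(\ref{k:cover}), (a) holds, and $\pidiff(Y')\rightarrow\pidiff(X')$
is surjective for all covers. Let $\omega\in\cls(X')$ become logarithmic on $Y'$,
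and let $R$ be the regular connection with the monodromy of $L=(\cO,d+\omega)$.
Then $L$ and $R$ are isomorphic on $Y'$, hence on $X'$. This proves (b).

Conversely, assume (a) and (b), and let $E$ be a connection on $X$. By (a), the
subgroup $G(f^*E)$ meets all components of $G(E)$. So it suffices to show that $E$
is preserved after passing to a cover of $X$, and the assumptions persist on
covers. By Theorem \ref{thm:structure}, we may therefore assume that
\[E=L_1\oplus\cdots\oplus L_m\oplus R\oplus N,\]
with $L_i$ of rank one, $R$ regular and $N$ vertical. We first treat the three
types separately.

Regular connections are preserved by Theorem \ref{thm:known}(\ref{k:rh}) and
(\ref{k:gro}). If $L$ has rank one and $f^*L$ is trivial, then $L$ is regular by
(b) and Lemma \ref{lem:rankone}, and hence trivial. So $f^*$ is injective on
$\Pic^\nabla(X)$, and direct sums of connections of rank one are preserved. Next,
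if $s\in\cO(X)$ and $f^*s=0$, then $ds$ is logarithmic by (b), and exact, so $s$ is
constant and thus zero. Hence $\rho\circ f:Y\rightarrow Z$ is dominant. If $N$ comes
from $N_0$ as in Definition \ref{def:vertical}, then
$G(f^*N)\subset G(N)\subset G(N_0)$ are subgroups of finite index. By (a), $N$ is
preserved.

Suppose that $f^*N'\cong f^*R'$, with $N'\in\langle N\rangle$ coming from $N_0'$,
and $R'\in\langle R\rangle$. Then $N_0'$ is regular, because $\rho\circ f$ is
dominant. So $N'\oplus R'$ is regular and hence preserved, which gives
$N'\cong R'$. By Lemma \ref{lem:goursat}, $R\oplus N$ is preserved.

Finally, suppose that $f^*M_1\cong f^*M_2$, with
$M_1\in\langle L_1\oplus\cdots\oplus L_m\rangle$ and
$M_2\in\langle R\oplus N\rangle$. Then $M_1$ is a direct sum of connections of rank
one. The same is true for $f^*M_2$, and hence for $M_2$, which is preserved. Since
$f^*$ is injective on $\Pic^\nabla(X)$, we get $M_1\cong M_2$. A second application
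of Lemma \ref{lem:goursat} shows that $E$ is preserved.
\end{proof}

For essential surjectivity, the main point is to extend vertical connections from
$Y$ to $X$.

\begin{proposition}\label{prop:extend}
Assume that $\pi_1^{\et}(Y)\rightarrow\pi_1^{\et}(X)$ is bijective, and that
$\cO(X')\rightarrow\cO(Y')$ is bijective for all covers $X'$ of $X$. Then every
vertical connection $N$ on $Y$ is the pullback of a connection on $X$.
\end{proposition}
\begin{proof}
As $\cO(X)=\cO(Y)$, we have $K:=K_X=K_Y$, and we can use the same variety $Z$ for
$X$ and for $Y$. If $Z$ is a point, then $N$ is trivial, so assume that it is not.
Let $N$ come from $N_0$ on $Z^\circ$, and put $X^\circ=\rho^{-1}(Z^\circ)$ and
$Y^\circ=f^{-1}(X^\circ)$. We show that along every prime divisor of $X$ outside
$X^\circ$, the connection $\rho^*N_0$ has trivial local monodromy and is regular.
By Theorem \ref{thm:known}(\ref{k:open}) and (\ref{k:ext}) it then extends to $X$.
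The pullback of the extension agrees with $N$ on $Y^\circ$, and hence on $Y$.

We begin with the monodromy. Let $\Gamma$ be a finite quotient of the monodromy
group of $N_0$, and $Z'\rightarrow Z^\circ$ the corresponding Galois cover. Its
pullback to $Y^\circ$ is connected, since $K$ is algebraically closed in $\C(Y)$.
This pullback extends to a Galois cover $Y'$ of $Y$, since $N$ is defined on all of
$Y$. By assumption $Y'$ comes from a Galois cover $X'$ of $X$ with group $\Gamma$.
The integral closure of $\cO(Z)$ in $\C(Z')$ is contained in $\cO(Y')=\cO(X')$,
compatibly with $\Gamma$. This gives a morphism of $\Gamma$-torsors
$X'|_{X^\circ}\rightarrow X^\circ\times_{Z^\circ}Z'$, necessarily an isomorphism.
So the local monodromies of $\rho^*N_0$ in $X$ map trivially to $\Gamma$. As the
monodromy group of $N_0$ is residually finite, they are trivial.

For the regularity, embed $Z$ in an affine space, with projective closure
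$\overline{Z}$. Choose a generically finite surjection $S\rightarrow\overline{Z}$
from a smooth projective variety, such that the preimage $D$ of
$\overline{Z}\setminus Z^\circ$ has strict normal crossings, $N_0$ has spectral
forms $\lambda_j$ over $\C(S)$, and the span $V$ of their polar parts is resolved.
Let $H_\infty$ be the pullback of the hyperplane at infinity. The effective divisor
\[Q:=P_V+H_\infty\]
is nef and big.

Let $W$ be either $X$ or $Y$, and $\Delta$ a prime divisor on $W$. Consider a finite
extension $K'$ of $\C(W)$, a $K$-embedding $\C(S)\rightarrow K'$, and an extension
$w$ of $\ord_\Delta$ to $K'$. For a divisor on $S$, let $w(\cdot)$ be the value of a
local equation at the center of $w$. We have $w(H_\infty)=0$, because $w\geq0$ on
$\cO(Z)$. Near the center, $\lambda_j=da_j+\eta_j$ with $\eta_j$ a section of
$\Omega^1_S(\log D)$. The form $\eta_j$ is logarithmic at $w$, so $\lambda_j$ is
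logarithmic at $w$ if and only if $w(a_j)\geq0$. By Proposition
\ref{prop:local}(1),
\begin{equation}\label{eq:criterion}
\text{the pullback of $N_0$ is regular along $\Delta$}
\quad\Longleftrightarrow\quad w(Q)=0.
\end{equation}

For $W=Y$ the left side always holds. So if $s\in H^0(S,\cO(mQ))\subset\C(S)$ with
$m\geq0$, then all conjugates of $s$ over $K$ are integral along all prime divisors
of $Y$. The minimal polynomial of $s$ over $K$ thus has coefficients in
$\cO(Y)=\cO(X)$.

Now let $W=X$. We have just seen that $w(s)\geq0$ for all such $s$. As $Q$ is nef
and big, Wilson's theorem \cite[Thm.~2.3.9]{Laz} provides an effective divisor
$\Theta$ such that $\cO(mQ-\Theta)$ is globally generated for all large $m$. A
section $s$ which generates it at the center of $w$ satisfies
\[0\leq w(s)=w(\Theta)-m\,w(Q).\]
Letting $m$ grow, we get $w(Q)=0$, and \eqref{eq:criterion} finishes the proof.
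\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Theorem \ref{thm:known}(\ref{k:cover}), condition (\ref{m1}) implies that $f$ is
bijective on $\pi_1^{\et}$, and that $\pidiff(Y')\cong\pidiff(X')$ for all covers.
So (\ref{m1}) implies (\ref{m2}).

From now on assume that $f$ is bijective on $\pi_1^{\et}$. Then the same holds for
$Y'\rightarrow X'$, for every cover $X'$. By Theorem \ref{thm:known}(\ref{k:rh}) and
(\ref{k:gro}), $X'$ and $Y'$ have the same regular connections. Moreover
$H^1(X',\C)\rightarrow H^1(Y',\C)$ is bijective, hence an isomorphism of mixed Hodge
structures, and so $\lgf(X')\cong\lgf(Y')$. Lemma \ref{lem:rankone} now shows that
(\ref{m2}) and (\ref{m3}) are equivalent.

Assume (\ref{m2}) and (\ref{m3}). Then the conditions of Theorem \ref{thm:surj}
hold, for $f$ and for every $f':Y'\rightarrow X'$. So $f^*$ and all $f'^*$ are fully
faithful, and their essential images are closed under subquotients. Since closed
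forms and $H^1$ correspond bijectively, so do exact forms. This means that
$\cO(X')\cong\cO(Y')$ for all covers.

Let $E$ be a connection on $Y$, and $u:Y'\rightarrow Y$ a cover as in Theorem
\ref{thm:structure}. It is the pullback of a cover $u_X:X'\rightarrow X$. The
essential image of $f'^*$ contains the regular connections, the connections of rank
one by (\ref{m2}), and the vertical connections by Proposition \ref{prop:extend}.
Hence $u^*E\cong f'^*E'$ for some connection $E'$ on $X'$. Then $E$ is a
subconnection of $u_*u^*E\cong f^*(u_{X*}E')$, so it lies in the essential image of
$f^*$. This proves (\ref{m1}).
\end{proof}

\section{Simply Connected Varieties and Examples}\label{sec:examples}
\begin{proof}[Proof of Corollary \ref{cor:gieseker}]
By Theorem \ref{thm:main} for $U\rightarrow\Spec\C$, all connections on $U$ are
trivial if and only if $\pi_1^{\et}(U)=1$ and $\cls(U)=0$. If $\pi_1^{\et}(U)=1$,
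then $H^1(U,\C)=0$, so $d$ identifies $\cO(U)/\C$ with $\cls(U)$.
\end{proof}

\begin{remark}
The corollary applies to varieties whose boundary cannot be contracted. Blow up
nine very general points on a smooth plane cubic, and let $U$ be the complement of
the strict transform $D$ of the cubic. Then $D^2=0$ and the normal bundle of $D$ is
not torsion, so $\cO(U)=\C$. The fundamental group of $U$ is normally generated by a
small loop around $D$, and this loop contracts inside an exceptional curve. So all
connections on $U$, and on all powers of $U$, are trivial.
\end{remark}

\begin{remark}
In Theorem \ref{thm:main}, closed forms cannot be replaced by functions. Let $Y$ be
the universal vector extension of an elliptic curve $X$. Then $Y\rightarrow X$ is an
$\A^1$-bundle, and all covers of $X$ and of $Y$ have only constant functions. But $Y$
has two independent invariant $1$-forms, both closed, whereas $\cls(X)$ has
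dimension one.
\end{remark}

\begin{remark}
The covers cannot be omitted either. Let $T$ be an Enriques surface with K3 cover
$\widetilde{T}$. Put $X=\A^1\times T$ and $Y=(\A^1\times\widetilde{T})/\{\pm1\}$,
where $-1$ acts by $t\mapsto-t$ and by the covering involution. The map
$t\mapsto t^2$ induces a morphism $f:Y\rightarrow X$, which is an isomorphism on
$\pi_1^{\et}=\Z/2\Z$. It is also bijective on closed $1$-forms, which on both sides
are the differentials of polynomials in $t^2$. On the double covers, however, $dt$
is not a pullback. So $f^*$ is bijective on regular connections and on connections
of rank one, but it is not an equivalence.
\end{remark}

\end{document}
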